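\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem*{hp}{Hypothesis A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{algo}{Algorithm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\wh}{\widehat}
\newcommand{\bits}{\{0,1\}}

\title{Learning Finite Automata: Logspace Pseudorandomness and\\
Computational Barriers from Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite automata are among the oldest models in learning theory. If running time
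is ignored, an automaton with $s$ states can be learned from $O(s\log s)$
examples. This paper shows that the Planted Clique conjecture, with no further
assumption, rules out efficient learning from any polynomial number of examples.
First, we turn the ordinary Planted Clique problem into a pseudorandom generator
of large stretch that has depth four and logarithmic fan-in. Second, we build
from it a pseudorandom function computable in deterministic logarithmic space.
Finally, we deduce that no polynomial-time estimator, proper or not, predicts
automata or branching programs noticeably better than a coin toss. It is enough
to assume hardness at a single super-polylogarithmic clique size. At polynomial
clique sizes, the construction also gives generators with arbitrary polynomial
stretch and polylogarithmic locality.
\end{abstract}

\section{Introduction}

A deterministic finite automaton (DFA) reads a binary word from left to right,
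moves among $s$ states, and labels the word according to its final state. In the
learning problem one observes
\begin{equation}\label{eq:model}
(X_1,f(X_1)),\dots,(X_n,f(X_n)),
\end{equation}
where the words $X_i$ are i.i.d.\ and $f$ is an unknown automaton. The task is to
predict the label of a new word. There are only $e^{O(s\log s)}$ automata with
$s$ states, so any of them that fits the data predicts well once $n\gg s\log s$.

The difficulty is computational. Finding a smallest consistent automaton is
NP-hard \cite{Gold}, but this does not constrain \emph{improper} estimators,
which may output any predictor. Pitt and Warmuth \cite{PW} showed that automata
are as hard to predict as any class that can be evaluated in logarithmic space.
Kearns and Valiant \cite{KV} then proved hardness under number-theoretic
assumptions such as the security of RSA. Hardness also follows from the
difficulty of refuting random $K$-SAT formulas \cite{DS}, from pseudorandom
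generators of constant locality and arbitrary polynomial stretch \cite{DV}, and
from any pseudorandom function in $\mathsf{NC}^1$. Such functions are known under
Diffie--Hellman, lattice and noisy parity assumptions \cite{NR,BPR,DJK}.

High-dimensional statistics relies on a different assumption, the hardness of
detecting a planted clique \cite{Jerrum,Kucera}. It explains computational
barriers in sparse PCA \cite{BR}, submatrix detection \cite{MW} and many other
problems \cite{BBH}. Typically the barrier costs a fixed power in sample size,
for instance the square of the sparsity in place of the sparsity. None of the
assumptions in the previous paragraph is known to follow from Planted Clique.

Planted Clique does give a one-way function \cite{JP}. By \cite{HILL,GGM} it
therefore gives pseudorandom functions computable in polynomial time, and
hardness of learning general circuits. This route does not reach automata,
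because the resulting functions are not known to be computable in logarithmic
space. The recent generic construction of low-depth pseudorandom functions by
Ding, Jain and Komargodski \cite{DJK} does not apply either, since it starts from
a weak pseudorandom function that already has low depth. Other work changes or
supplements the conjecture. The learning lower bounds of Applebaum, Barak and
Wigderson \cite{ABW} combine a planted problem on sparse hypergraphs with a local
generator. Abram et al.\ \cite{ABIKN} introduce new planted subgraph assumptions.
Ghosal et al.\ \cite{GHJS} obtain public-key encryption from quasi-polynomial
hardness of Planted Clique together with a conjecture on noisy linear equations.

This leaves three questions about the conjecture in its ordinary form.
(1) Does it give a generator of large stretch in which each output bit reads
little of the seed? (2) Does it give a pseudorandom function in logarithmic
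space? (3) Does it imply that automata cannot be learned efficiently? We answer
all three affirmatively. To our knowledge, none of these implications was known.

\subsection{Main contributions}

\paragraph{A generator from ordinary Planted Clique}
Suppose the vertices came with a partition having exactly one clique vertex in
each part, as in the partite conjecture of Brennan and Bresler \cite{BB}. Then a
simple local generator would be available. In the ordinary problem the number of
clique vertices in a part is random and hidden. We deal with this by attaching a
random linear equation to each pair of vertices and outputting a solution of the
equations selected by the clique. The resulting generator has depth four and
small fan-in (Theorem \ref{thm:gen}).

\paragraph{Pseudorandom functions in logarithmic space}
The tree construction of Goldreich, Goldwasser and Micali \cite{GGM} turns a
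generator into a pseudorandom function. Direct evaluation spends $\Theta(\log N)$
bits of memory on each level of the tree, where $N$ is the number of vertices.
This is more than the number of input bits that a level provides. Our generator
has small enough fan-in for the tree evaluation procedure of Cook and Mertz
\cite{CM} to apply, and the cost per level falls to $O(\log\log N)$. A
superpolynomial domain then fits in logarithmic space (Theorem \ref{thm:prf}).

\paragraph{Computational lower bounds}
Under the same hypothesis, efficient estimators of automata have worst-case error
$1/2-o(1)$ at every polynomial sample size. The same holds for branching programs
under the uniform distribution, even when the estimator may ask for labels of
words of its choice (Theorem \ref{thm:main}). Planted Clique thus forces a
superpolynomial gap between the statistical and the computational sample
complexity of these classes.

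\subsection{Organization}
Section \ref{sec:problem} defines the models and the loss, and Section
\ref{sec:rate} records the rate attainable without a time limit. Section
\ref{sec:lower} states the main results and describes the reductions. All proofs
for that section are in Section \ref{sec:proofs}.

\subsection{Notation}
We write $[m]=\{1,\dots,m\}$, and $\log$ has base two. Bits are identified with
elements of $\F_2$. The symbol $U$ denotes a uniform bit string of the appropriate
length, independent of everything else, and $\TV$ is total variation distance.
For a test $D$ with values in $\bits$, $\QQ D$ is the probability that it outputs
$1$ under $\QQ$. Its \emph{advantage} for a pair of experiments is the difference
of these probabilities. An algorithm is \emph{efficient} if it is randomized,
knows $N$, and runs in time polynomial in $N$. A sequence is \emph{negligible} if
it is $O(N^{-c})$ for every $c$. Constructions are described for sufficiently
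large $N$ only.

When a test needs a uniform index from a finite set, it draws from a set whose
size is the next power of two and outputs $0$ on the unused values. This reduces
its advantage by a factor of at most two.

\section{Problem Formulation}\label{sec:problem}

\subsection{Parameter space}
Let $\mathcal A(s)$ be the set of functions $\bits^s\to\bits$ computed by a DFA
with at most $s$ states. A \emph{branching program} is a directed acyclic graph
with a start node and with sinks labelled $0$ or $1$. Every other node names a
coordinate of the input and has one outgoing edge for each value of that
coordinate. The output is the label of the sink reached. Let $\mathcal B(s)$ be
the set of functions $\bits^s\to\bits$ computed by a branching program with at
most $s$ nodes. In \eqref{eq:model}, $f$ belongs to one of these classes and the
$X_i$ follow a design distribution $\mu$ on $\bits^s$.

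\subsection{Prediction loss}
An estimator $\wh f$ receives the sample and an independent word $X^\star\sim\mu$,
and returns a bit. Its risk is
\[
R_{n,\mu}(\wh f,f)=\PP\{\wh f(X^\star)\ne f(X^\star)\},
\]
where the probability covers the sample, the new word and the estimator's
randomness. The form of $\wh f$ is unrestricted. A polynomial-time estimator runs
in time polynomial in $s+n$ on all inputs. An estimator \emph{with queries} may
also evaluate $f$ at adaptively chosen words before it sees $X^\star$.

\section{Minimax Upper Bound}\label{sec:rate}

For comparison with the lower bounds, we recall the classical counting bound
\cite{BEHW}.

\begin{proposition}\label{prop:occam}
Let $s\ge2$ and let $\mathcal F$ be $\mathcal A(s)$ or $\mathcal B(s)$. Any
estimator that predicts with a member of $\mathcal F$ consistent with the sample
satisfies
\[
\sup_\mu\sup_{f\in\mathcal F}R_{n,\mu}(\wh f,f)\le\frac{4s\ln s+1}{n}.
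\]
\end{proposition}

\begin{proof}
We have $|\mathcal A(s)|\le(2s^2)^s$ and $|\mathcal B(s)|\le(s^3+2)^s$, and both
are at most $s^{4s}$. The probability that some function of error above $u$ fits
the sample is at most $\min\{1,|\mathcal F|e^{-nu}\}$. Integrate over $u\ge0$.
\end{proof}

\section{Computational Lower Bounds}\label{sec:lower}

\paragraph{Planted Clique}
In the random graph $\mathcal G(N,1/2)$, the edges on $N$ vertices are decided by
independent fair coins. The graph $\mathcal G(N,1/2,K)$ is obtained from it by
adding all edges inside a uniformly random set of $K$ vertices. Write $\PP_0^G$
and $\PP_1^G$ for these two laws.

\begin{hp}
There is an integer sequence $K=K(N)\le\sqrt N$, computable in time polynomial in
$N$ and with $\log K/\log\log N\to\infty$, such that every efficient test $\psi$
satisfies
\[
\liminf_{N\to\infty}\big(\PP_0^G\psi+\PP_1^G(1-\psi)\big)>0 .
\]
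\end{hp}

The usual conjecture asserts hardness whenever $K\le N^{1/2-\varepsilon}$, so it
implies Hypothesis A. The hypothesis concerns one clique size, which may be as
small as $(\log N)^{\log\log\log N}$, and it excludes only tests whose errors
tend to zero along a subsequence.

\paragraph{Main results}
The first theorem should be compared with Proposition \ref{prop:occam}.

\begin{thm}\label{thm:main}
Under Hypothesis A there are polynomial-time samplable distributions $\mu_s$ on
$\bits^s$ such that the following holds for all positive integers $a$ and $c$.
\begin{enumerate}
\item For every randomized polynomial-time estimator $\wh f$ and all sufficiently
large $s$,
\[
\min_{n\le s^a}\ \max_{f\in\mathcal A(s)}R_{n,\mu_s}(\wh f,f)\ge\frac12-s^{-c}.
\]
\item The same bound holds for $\mathcal B(s)$ under the uniform design, even for
estimators with queries.
\end{enumerate}
\end{thm}

It is a consequence of the next theorem.

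\begin{thm}\label{thm:prf}
Under Hypothesis A there are an efficiently samplable key $\kappa$ and functions
$f_\kappa:\bits^N\to\bits$ with the following properties.
\begin{enumerate}
\item A deterministic machine with read-only access to $\kappa$ and $x$ computes
$f_\kappa(x)$ in space $O(\log N)$.
\item Every efficient test with oracle access has negligible advantage in
distinguishing $f_\kappa$ from a uniformly random function.
\end{enumerate}
\end{thm}

\begin{remark}
Queries cannot be allowed in the first part of Theorem \ref{thm:main}, because
they make automata learnable \cite{Angluin}. The design $\mu_s$ is not uniform:
it repeats one uniform word many times. Hardness for automata under the uniform
design is known from local generators \cite{DV}, and we do not derive it from
Hypothesis A. Nor do we claim that $f_\kappa$ lies in $\mathsf{NC}^1$.
\end{remark}

The reduction has two parts. Section \ref{sec:gen} passes from Planted Clique to
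a generator, and Section \ref{sec:prf} passes from the generator to $f_\kappa$.

\subsection{From Planted Clique to a generator}\label{sec:gen}

A \emph{generator} is a random map $G:\bits^\sigma\to\bits^\tau$ whose description
can be sampled efficiently, and which can be evaluated in polynomial time from
that description. A test receives either $(G,G(U))$ or $(G,U)$. We call $G$
\emph{weakly secure} if the advantage of every efficient test tends to zero, and
\emph{secure} if it is negligible. The description is public, so one draw of $G$
can be used with many seeds.

Fix a polynomial-time computable integer sequence $b=b(N)$ with
\begin{equation}\label{eq:b}
b/\log\log N\to\infty,\qquad 6b\le\log K .
\end{equation}
Put $\nu=\lceil\log N\rceil$, $k=2^b$ and $\delta=K/N$. Let $L$ be the least power
of two with $L\delta\ge b^2$, and set
\[
\lambda=L\delta\in[b^2,2b^2),\qquad I=[0.9\lambda,1.1\lambda]\cap\mathbb Z,\qquad
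M=\lfloor1.1\lambda\rfloor,\qquad w=\lceil0.75\lambda^2\rceil .
\]
For large $N$ we have $k^6\le K\le\sqrt N\le L\le N$, and
\begin{equation}\label{eq:dim}
0.29\lambda^2\le 2w-mm'\le w\qquad\text{for all }m,m'\in I .
\end{equation}

We work with binary matrices whose rows and columns are both indexed by
$[k]\times[L]$. Each side has $k$ parts, and each part has $L$ labels. Under
$\BB_0$ the entries are independent fair bits. Under $\BB_1$ each row and each
column is marked independently with probability $\delta$. The entries whose row
and column are both marked equal $1$, and the others are independent fair bits.

To motivate the construction, suppose that row part $i$ had exactly one marked
label $a_i$ and column part $j$ exactly one marked label $a_j'$. Flipping each
block by a random bit would then show that the $k^2$ entries $T(i,a_i,j,a'_j)$ of
a public random table $T$ look random, although only $2k\log L$ bits select them.
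This argument fails when a part has two marked labels, because the table is then
forced to repeat entries. We therefore mask each entry with its own linear
function of a longer random vector.

\paragraph{The basic map}
It has three ingredients.
\begin{itemize}
\item A \emph{table} $T$ assigns to each $(i,a,j,a')\in([k]\times[L])^2$ an
independent uniform pair $(e,c)\in\F_2^{2w}\times\F_2$. We read this pair as the
equation $\langle e,y\rangle=c$ in the unknown $y\in\F_2^{2w}$.
\item A \emph{secret} $S=(S_1,\dots,S_k,S'_1,\dots,S'_k)$ consists of $2k$ lists
of labels. Each list is generated from $M+1$ independent uniform strings of $\nu$
bits. The first string, read as a binary fraction in $[0,1)$, gives a length
$m\in I$ through the quantile function of $\mathrm{Bin}(L,\delta)$ conditioned on
$I$. The other strings give $M$ uniform labels, and the list keeps the first $m$.
The quantile function can be computed exactly in time polynomial in $N$.
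\item A \emph{payload} is an array $z=(z_{ij})_{i,j\in[k]}$ with
$z_{ij}\in\F_2^w$.
\end{itemize}
Let $\Sigma_{ij}$ be the system of the equations $T(i,a,j,a')$ with $a\in S_i$
and $a'\in S'_j$. Suppose that it is consistent and that its solution space has
dimension $r\le w$. Read off a solution $v_0$ and a basis $v_1,\dots,v_r$ of the
kernel from the reduced row echelon form, and put
\[
\Sol(\Sigma_{ij},z_{ij})=v_0+\sum_{p=1}^r(z_{ij})_p\,v_p .
\]
In all other cases put $\Sol(\Sigma_{ij},z_{ij})=0$. The basic map is
\[
\Gamma_T(S,z)=\big(\Sol(\Sigma_{ij},z_{ij})\big)_{i,j\in[k]} .
\]
Storing values as a random solution of a linear system, in a way that hides which
equations were used, is familiar from oblivious key-value stores \cite{GPRTY}.
Here it also absorbs the unknown number of marked labels.

Let $\QQ_1$ be the law of $(T,\Gamma_T(S,z))$ for independent $T$, $S$ and uniform
$z$. Let $\QQ_0$ be the law of $(T,U)$. The following reduction sends $\BB_0$ to
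$\QQ_0$ exactly, and $\BB_1$ to $\QQ_1$ up to a small error in total variation.

\begin{algo}[Reduction to the basic map]\label{algo:red}
The input is a binary matrix $A$.
\begin{enumerate}
\item Draw independent uniform vectors $y_{ij}\in\F_2^{2w}$ for $i,j\in[k]$.
\item For each $(i,a,j,a')$ draw an independent uniform $e\in\F_2^{2w}$, and set
\[
T(i,a,j,a')=\big(e,\ \langle e,y_{ij}\rangle+A_{(i,a),(j,a')}+1\big).
\]
\item Return $(T,y)$.
\end{enumerate}
\end{algo}

The basic map only doubles the payload, but its secret is much shorter than its
output. We can therefore iterate it along a binary tree with a fresh secret at
each node. A final sum of independent copies makes the advantage negligible.

\begin{algo}[The generator]\label{algo:gen}
Put $\beta=\lfloor b/2\rfloor$.
\begin{enumerate}
\item \textbf{Expansion.} The description of $G_{\rm weak}$ consists of
independent tables $T_v$, one for each binary word $v$ of length at most $b$. Its
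seed contains the bits of a secret $S_v$ for each such $v$, and one payload
$z_\emptyset$. Starting from the empty word, compute
\[
y_v=\Gamma_{T_v}(S_v,z_v).
\]
If $|v|<b$, let the two halves of the block $(y_v)_{ij}$ be $(z_{v0})_{ij}$ and
$(z_{v1})_{ij}$. Output $(y_v)_{|v|=b}$.
\item \textbf{Amplification.} Add, over $\F_2$, the outputs of $\nu^2$ copies of
$G_{\rm weak}$ with independent descriptions and independent seeds. Let $\sigma$
be the total seed length, and keep the first $2^\beta\sigma$ bits of the sum.
\end{enumerate}
\end{algo}

\begin{thm}\label{thm:gen}
Assume Hypothesis A and \eqref{eq:b}. Algorithm \ref{algo:gen} defines a secure
generator $G:\bits^\sigma\to\bits^{2^\beta\sigma}$ with $4^b\le\sigma\le N$. It is
computed by a circuit of depth four with polynomially many gates, each a Boolean
function of $O(\log N+b^9)$ bits. Given the description of $G$, the wiring can be
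computed and each gate can be evaluated in time polynomial in $N$.
\end{thm}

\subsection{From the generator to pseudorandom functions}\label{sec:prf}

Cut the output of $G$ into blocks $G^{(u)}$ of $\sigma$ bits, indexed by
$u\in\bits^\beta$. Following \cite{GGM}, define for a seed $\omega$ and a depth
$h$
\begin{equation}\label{eq:ggm}
F_{G,\omega}(u_1,\dots,u_h)=G^{(u_h)}\circ\cdots\circ G^{(u_1)}(\omega).
\end{equation}
For Theorem \ref{thm:prf} we choose
\begin{equation}\label{eq:choice}
b=\min\big\{\lfloor(\log K)/6\rfloor,\lfloor\nu^{1/9}\rfloor\big\},\qquad
h=\lfloor\nu/\log\nu\rfloor .
\end{equation}
Then \eqref{eq:b} holds and every gate has fan-in $O(\log N)$, so all truth tables
have polynomial size. The key $\kappa$ consists of the circuit of $G$ with its
truth tables, a uniform seed $\omega$, and a uniform matrix
$\Phi\in\F_2^{h\beta\times N}$. We set
\begin{equation}\label{eq:prf}
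f_\kappa(x)=\text{the first bit of }F_{G,\omega}(\Phi x).
\end{equation}
Hashing the input in this way is a standard device due to Levin \cite{Levin}.

Each level of \eqref{eq:ggm} provides $\beta$ input bits and will cost
$O(\log\log N)$ bits of memory. Since $\beta/\log\log N\to\infty$, the domain is
superpolynomial while the memory is logarithmic. This comparison is the reason
for the lower bound on $K$ in Hypothesis A.

Taking $b$ large and $h$ constant gives a local generator instead.

\begin{corollary}\label{cor:local}
Suppose that Hypothesis A holds with $K\ge N^\alpha$ for a constant $\alpha>0$.
For every constant $a>1$ there is a secure generator with seed length
$\sigma=N^{\Theta(1)}$ and output length at least $\sigma^a$, in which each output
bit depends on $(\log\sigma)^{O(1)}$ seed bits.
\end{corollary}

\begin{remark}
Under subexponential assumptions, polylogarithmic locality is easy to obtain by
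running a primitive on a polylogarithmic seed. That shortcut is unavailable here,
because Planted Clique can be solved in quasi-polynomial time.
\end{remark}

\section{Proofs}\label{sec:proofs}

We prove Theorem \ref{thm:gen} first, then Theorem \ref{thm:prf} and Corollary
\ref{cor:local}, and finally Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:gen}}

Three lemmas are needed. The first identifies the output law of the reduction.

\begin{lemma}\label{lem:tv}
If $A\sim\BB_0$, the output of Algorithm \ref{algo:red} has law $\QQ_0$. If
$A\sim\BB_1$, its law is within $o(k^{-2})$ of $\QQ_1$ in total variation.
\end{lemma}

\begin{proof}
Under $\BB_0$, the right side of every equation contains its own fair bit. Hence
$T$ is uniform and independent of $y$.

Now let $A\sim\BB_1$. List the marked labels of each part in uniformly random
order, and call the collection of lists $\widetilde S$. These lists are
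independent. Each has length $\mathrm{Bin}(L,\delta)$ and, given its length, is a
uniform sequence of distinct labels. The law of such a list differs from that of
a list in $S$ for three reasons. The binomial length falls outside $I$ with
probability at most $2e^{-\lambda/300}$, by the Chernoff bound. The use of $\nu$
bits changes the probability of each length in $I$ by at most $1/N$. Independent
labels contain a repetition with probability at most $M^2/L$. Therefore
\begin{equation}\label{eq:lists}
\TV(\widetilde S,S)\le2k\Big(2e^{-\lambda/300}+\frac{M+1}N+\frac{M^2}L\Big)
=o(k^{-2}),
\end{equation}
where we used $\lambda\ge b^2$, $M=O(b^2)$ and $N\ge L\ge k^6$. Any value that
$\widetilde S$ and $S$ can both take consists of lists with distinct labels and
lengths in $I$. By coupling, it suffices to compare the two experiments given
such a value.

In both experiments the coefficient vectors $e$ are independent and uniform. The
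system $\Sigma_{ij}$ uses $mm'$ of them, for some $m,m'\in I$. They are linearly
dependent with probability at most $2^{mm'-2w}$. By \eqref{eq:dim}, all $k^2$
systems have full row rank except with probability
$k^22^{-0.29\lambda^2}=o(k^{-2})$. Condition on all coefficient vectors, assume
this rank condition, and let $\Lambda_{ij}$ be the coefficient matrix of
$\Sigma_{ij}$.

In both experiments the blocks are now independent. The right sides of the
equations outside the systems $\Sigma_{ij}$ are fair bits, independent of
everything else. Let $c_{ij}$ be the vector of right sides of $\Sigma_{ij}$. In
Algorithm \ref{algo:red}, $y_{ij}$ is uniform and $c_{ij}=\Lambda_{ij}y_{ij}$,
because the corresponding entries of $A$ equal $1$. Under $\QQ_1$, $c_{ij}$ is
uniform. The solution space has dimension $2w-mm'\le w$, so $y_{ij}$ is uniform on
$\{y:\Lambda_{ij}y=c_{ij}\}$. Since $\Lambda_{ij}$ is onto, both descriptions give
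the uniform law on $\{(y,c):\Lambda_{ij}y=c\}$. The conditional laws thus
coincide, and the lemma follows.
\end{proof}

The second lemma transfers Hypothesis A to the basic map. As in \cite{BR,GMZ}, we
use only a small fraction of the vertices, so that their clique indicators are
nearly independent. By \cite[Theorem 4]{DF}, the indicators that $N'$ fixed
vertices belong to a uniform $K$-subset of $[N]$ are within $4N'/N$ in total
variation of independent Bernoulli$(K/N)$ variables. Averaging a test over many
subgraphs to amplify its advantage is in the spirit of \cite{HS}.

\begin{lemma}\label{lem:base}
Under Hypothesis A, every efficient test $D$ satisfies
$|\QQ_1D-\QQ_0D|\le k^{-3/2}$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
Put $\eta=k^{-3/2}$ and $J=k^4$. We construct a test $\psi$ for Planted Clique.
Take the first $N'=2kLJ$ vertices of the graph, and note that
\[
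N'/N\le4b^2k^5/K\le4b^2/k\to0 .
\]
Divide them into $J$ disjoint groups, each with $kL$ row vertices and $kL$ column
vertices. Apply Algorithm \ref{algo:red} and then $D$ to the matrix of edges
between the rows and columns of each group. Let $\wh p$ be the average of the $J$
answers. Let $\wh p_0$ be the average answer of $D$ on $J$ independent draws from
$\QQ_0$. Set $\psi=1$ if $|\wh p-\wh p_0|>\eta/4$.

Under $\PP_0^G$, the difference $\wh p-\wh p_0$ has mean zero and variance at most
$1/(2J)$. Chebyshev's inequality gives $\PP_0^G\psi\le8/(J\eta^2)=8/k$.

Under $\PP_1^G$, the $J$ matrices are jointly within $4N'/N$ of independent draws
from $\BB_1$. Suppose that $N$ is large and $|\QQ_1D-\QQ_0D|>\eta$. For
independent draws from $\BB_1$, Lemma \ref{lem:tv} gives
$|\E(\wh p-\wh p_0)|\ge\eta/2$, and the variance bound is unchanged. Hence
$\PP_1^G(1-\psi)\le8/k+4N'/N$. If there were infinitely many such $N$, both errors
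would tend to zero along them, contrary to Hypothesis A.
\end{proof}

The third lemma is a form of the XOR lemma for generators; see \cite{MT}. We
include a proof for uniform algorithms, following Levin's isolation argument
\cite{Levin}.

\begin{lemma}\label{lem:xor}
The sum over $\F_2$ of $t=\nu^2$ independent copies of a weakly secure generator
is secure.
\end{lemma}

\begin{proof}
Let $\PP_1$ and $\PP_0$ be the laws of $(G,G(U))$ and $(G,U)$ for one copy.
Suppose that, for an integer $a\ge1$ and infinitely many $N$, an efficient test
$D$ has advantage at least $\varepsilon=N^{-a}$ in absolute value against the sum.
We consider only these $N$. For a prefix $\pi=((G_1,y_1),\dots,(G_j,y_j))$, define
\[
\phi(\pi)=\E\Big[D\Big(G_1,\dots,G_t,\sum_{i\le j}y_i+\sum_{i>j}Y_i\Big)
-D(G_1,\dots,G_t,U)\Big],
\]
where the pairs $(G_i,Y_i)$ with $i>j$ are independent draws from $\PP_1$. Then
$|\phi|\le1$ and $|\phi(\emptyset)|\ge\varepsilon$. For $j<t$,
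\begin{equation}\label{eq:mart}
\E_{\xi\sim\PP_1}\phi(\pi,\xi)=\phi(\pi),\qquad
\E_{\xi\sim\PP_0}\phi(\pi,\xi)=0 .
\end{equation}
The second identity holds because one independent uniform summand makes the sum
uniform. Put $\gamma=\varepsilon/100$ and $\theta_j=2^j\varepsilon$. By sampling
and Hoeffding's inequality, we can efficiently compute an estimate
$\wh\phi\in[-1,1]$ of any value of $\phi$ that is accurate to within $\gamma$
except with probability $2^{-N}$.

We first search for a suitable prefix, starting from the empty one. At a prefix
$\pi$ of length $j$, draw $N/\gamma$ samples $\xi$ from each of $\PP_0$ and
$\PP_1$. If some sample has $|\wh\phi(\pi,\xi)|\ge3\theta_j$, append the first such
sample and continue. Otherwise stop. Stop in any case at length $t-1$.

Suppose that all estimates are accurate. Since
$3\theta_j-\gamma\ge\theta_{j+1}$, the search maintains $|\phi(\pi)|\ge\theta_j$.
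Thus $j\le a\log N<t-1$ throughout, and the forced stop is never reached. At a
prefix that violates
\begin{equation}\label{eq:light}
\PP_i\{|\phi(\pi,\xi)|>4\theta_j\}\le\gamma\qquad(i=0,1),
\end{equation}
the samples miss the displayed event with probability at most
$(1-\gamma)^{N/\gamma}\le e^{-N}$. Hence, with probability $1-o(1)$, the final
prefix satisfies \eqref{eq:light} and $|\phi(\pi)|\ge\theta_j$, and the sign
$\chi$ of $\wh\phi(\pi)$ is the sign of $\phi(\pi)$.

On input $\xi$, let $Z$ be $\wh\phi(\pi,\xi)$ clipped to $[-4\theta_j,4\theta_j]$.
Output $1$ with probability $1/2+\chi Z/(8\theta_j)$, rounded to $N$ binary
digits. For a prefix as above, estimation changes the mean by at most
$\gamma+2^{1-N}$, and clipping changes it by at most $\gamma$. So
$|\E_{\PP_i}Z-\E_{\PP_i}\phi(\pi,\xi)|\le3\gamma$ for $i=0,1$. By \eqref{eq:mart},
the advantage before rounding is at least
\[
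\frac{\theta_j-6\gamma}{8\theta_j}>\frac19 .
\]
We have built an efficient test with advantage at least $1/9-o(1)$ against one
copy, for infinitely many $N$. This contradicts weak security.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We verify security, stretch and circuit structure in turn.

\smallskip\noindent\textbf{Step 1.}
Order the $2k-1$ words in Algorithm \ref{algo:gen} as $v_1,v_2,\dots$, with
parents before children. In experiment $r$, replace $y_{v_1},\dots,y_{v_r}$ by
independent uniform strings and compute the remaining $y_v$ as in the algorithm.
Reveal all tables and the output. Experiment $0$ gives
$(G_{\rm weak},G_{\rm weak}(U))$, and experiment $2k-1$ gives $(G_{\rm weak},U)$.

In experiment $r-1$, the payload $z_{v_r}$ is part of the seed or half of a
uniform string that is not revealed. It is therefore uniform, and it is used only
to compute $y_{v_r}$. Given a pair $(T,y)$, put $(T_{v_r},y_{v_r})=(T,y)$ and
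simulate everything else. This produces experiment $r-1$ if $(T,y)\sim\QQ_1$ and
experiment $r$ if $(T,y)\sim\QQ_0$. Choosing $r$ at random turns a test with
advantage $\varepsilon$ against $G_{\rm weak}$ into a test with advantage
$\varepsilon/(2k)$ for $\QQ_1$ against $\QQ_0$. Lemma \ref{lem:base} gives
$|\varepsilon|\le2k^{-1/2}$ for large $N$. So $G_{\rm weak}$ is weakly secure, and
the sum of $\nu^2$ copies is secure by Lemma \ref{lem:xor}. Discarding output bits
preserves security.

\smallskip\noindent\textbf{Step 2.}
The sum has $2wk^3$ bits. The seed length is
\[
\sigma=\nu^2\big(wk^2+(2k-1)\cdot2k(M+1)\nu\big)\le5\nu^3wk^2 ,
\]
since $M+1\le w$. The ratio of these lengths is at least $2k/(5\nu^3)$, which
exceeds $2^\beta$ for large $N$ by \eqref{eq:b}. Hence the truncation in
Algorithm \ref{algo:gen} is possible. Also $k^2\le\sigma\le N$, because
$k\le N^{1/12}$.

\smallskip\noindent\textbf{Step 3.}
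The first layer of the circuit looks up equations. Fix a copy, a word $v$, a block
$(i,j)$ and positions $p,p'\in[M]$. The layer computes the $2w+1$ bits of the
entry of $T_v$ selected by the $p$-th label of row list $i$ and the $p'$-th label
of column list $j$. If either list is too short, it gives the equation $0=0$. Each
of these bits depends on two lengths and two labels, hence on at most $4\nu$ seed
bits.

The second layer computes the output of each copy. Algorithm \ref{algo:gen} never
mixes different blocks. For $|v|=b$, the block $(y_v)_{ij}$ is therefore
determined by $(z_\emptyset)_{ij}$ and by the equations for block $(i,j)$ at the
$b+1$ prefixes of $v$. Trivial equations do not affect $\Sol$. Each output bit is
thus a single gate with
\[
w+(b+1)M^2(2w+1)=O(b^9)
\]
inputs. Two more layers, of fan-in $\nu$, add the $\nu^2$ copies. There are
polynomially many gates, and each is evaluated in polynomial time by table lookup,
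Gaussian elimination or addition.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:prf} and Corollary \ref{cor:local}}

Security rests on the hybrid argument of \cite{GGM}. We repeat it to confirm that
the whole tree may share one public description.

\begin{lemma}\label{lem:ggm}
Let $G$ be secure, let $\omega$ be uniform, and let $h\le N$ be computable in
polynomial time. An efficient test that is given $G$ has negligible advantage in
distinguishing oracle access to $F_{G,\omega}$ from oracle access to an
independent uniform function $\bits^{h\beta}\to\bits^\sigma$.
\end{lemma}

\begin{proof}
View \eqref{eq:ggm} as a labelling of a $2^\beta$-ary tree in which $G$ maps the
label of a node to the labels of its children. Let $Q$ be a polynomial bound on
the number of queries. For $0\le r<h$ and $0\le i\le Q$, define experiment $(r,i)$
as follows. Number the nodes at depth $r$ in the order in which queries first pass
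through them. The children of the first $i$ nodes receive independent uniform
labels. Each later node receives a uniform label, and its children are labelled by
$G$. All deeper labels are computed by $G$.

Experiment $(0,0)$ gives $F_{G,\omega}$, and experiment $(h-1,Q)$ gives a uniform
function. Experiments $(r,Q)$ and $(r+1,0)$ have the same law. Given $(G,y)$, use
$y$ to label the children of the $i$-th node at depth $r$. This simulates
experiment $(r,i-1)$ if $y=G(U)$ and experiment $(r,i)$ if $y=U$. With $(r,i)$
chosen at random, an advantage $\varepsilon$ against the oracle gives an advantage
of at least $|\varepsilon|/(2hQ)$ in absolute value against $G$. Hence
$\varepsilon$ is negligible.
\end{proof}

The space bound rests on the procedure of Cook and Mertz \cite{CM}; see also the
exposition in \cite{Goldreich}. The interpolation identity and the packing of bits
into field elements come from these works. We need a version for gates with many
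one-bit inputs, and give its proof in full.

\begin{lemma}\label{lem:cm}
Consider a circuit of depth $d\ge1$ with $W$ gates. Its inputs are given bits, and
every other gate is a Boolean function of at most $\ell$ bits, given by its truth
table, where $\ell\ge2$. With read-only access to the circuit, the value of any
gate can be computed deterministically in space $O(\ell+\log W+d\log\ell)$.
\end{lemma}

\begin{proof}
Put $g=\lceil\log\ell\rceil$ and $r=\lceil\ell/g\rceil$. Let $\F$ be the field with
$q=2^{2g+1}$ elements. Choose $\zeta_1,\dots,\zeta_g\in\F$ linearly independent
over $\F_2$, and let $V$ be their span. Index the input wires of a gate by pairs
$(p,t)\in[r]\times[g]$. Unused positions carry $0$ and are ignored by the gate.
Encode the input bits $(c_{p,t})$ as the vector $v\in V^r$ with
$v_p=\sum_tc_{p,t}\zeta_t$. The gate function $\varphi:V^r\to\bits$ agrees on
$V^r$ with the polynomial
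\[
P(X_1,\dots,X_r)=\sum_{v\in V^r}\varphi(v)\prod_{p=1}^r\
\prod_{u\in V\setminus\{v_p\}}\frac{X_p-u}{v_p-u},
\]
whose degree is at most $r(2^g-1)<q-1$. The sum of $\alpha^j$ over the nonzero
$\alpha\in\F$ is $0$ for $0<j<q-1$. For $j=0$ it is $1$, since $q-1$ is odd.
Expanding in powers of $\alpha$ therefore gives
\begin{equation}\label{eq:interp}
\sum_{\alpha\in\F\setminus\{0\}}P(\alpha\rho+v)=P(v)=\varphi(v)
\qquad\text{for all }\rho\in\F^r,\ v\in V^r .
\end{equation}

We use $r+1$ global registers, each holding an element of $\F$. For a gate $o$, a
register $R$ and a scalar $\gamma\in\F$, the procedure $\Add(o,R,\gamma)$ adds
$\gamma$ times the value of $o$ to $R$. It leaves the other registers as it found
them, whatever they contain. For an input gate it does this directly. Otherwise,
let $R_1,\dots,R_r$ be the other registers in their fixed order. For each nonzero
$\alpha\in\F$ the procedure takes the following steps.
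\begin{enumerate}
\item Multiply $R_1,\dots,R_r$ by $\alpha$.
\item For each wire $(p,t)$ of $o$, call $\Add(o_{p,t},R_p,\zeta_t)$, where
$o_{p,t}$ is the gate feeding that wire.
\item Add $\gamma P(R_1,\dots,R_r)$ to $R$.
\item Repeat the calls of step 2, and then multiply $R_1,\dots,R_r$ by
$\alpha^{-1}$.
\end{enumerate}

We prove correctness by induction on depth. Let $\rho$ be the initial content of
$(R_1,\dots,R_r)$, and let $v$ encode the inputs of $o$. A recursive call may
borrow $R$, but on return it has changed only its own target. So in step 3 the
registers $R_1,\dots,R_r$ hold $\alpha\rho+v$. Step 4 restores $\rho$, because
$\F$ has characteristic two. By \eqref{eq:interp}, the total added to $R$ is
$\gamma\varphi(v)$. Starting from zero registers with $\gamma=1$ yields the value
of the desired gate.

The registers occupy $(r+1)(2g+1)=O(\ell)$ bits. Each pending call stores the
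index of $R$, the scalars $\gamma$ and $\alpha$, a step number and a wire index.
This takes $O(\log\ell)$ bits per call. Names of gates are not kept on the stack.
The current gate is found when needed by following the stored wire indices from
the top gate, using $O(\log W+\log\ell)$ bits. The polynomial $P$ is evaluated term
by term in $O(\ell+\log W)$ bits of scratch space, which is released before the
next call. The field can be found by exhaustive search, and its arithmetic
performed, in space $O(g)$. These bounds add up to the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prf}]
Take the function \eqref{eq:prf} with the parameters \eqref{eq:choice}. By Theorem
\ref{thm:gen}, its key can be sampled efficiently.

\smallskip\noindent\textbf{Step 1.}
Write $\Phi x=(u_1,\dots,u_h)$, and stack $h$ copies of the circuit of $G$. The
first copy reads $\omega$, and copy $r+1$ reads output block $u_r$ of copy $r$.
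Then $f_\kappa(x)$ is the value of the first gate in block $u_h$ of the last copy.
This circuit has polynomially many gates, depth at most $4h$ and fan-in $O(\nu)$.
It need not be stored. Any wire or truth table entry can be recovered from
$(\kappa,x)$ in space $O(\log N)$, since $u_r$ consists of $\beta$ inner products
over $\F_2$. Lemma \ref{lem:cm} now gives total space
$O(\nu+h\log\nu)=O(\log N)$.

\smallskip\noindent\textbf{Step 2.}
Consider an efficient test that makes at most $Q$ queries, which we may assume
distinct. By Lemma \ref{lem:ggm}, replacing $F_{G,\omega}$ in \eqref{eq:prf} by a
uniform function changes its acceptance probability negligibly. After this
replacement, the answers are independent fair bits until two queries have the same
image under $\Phi$. Couple this experiment with one in which all answers are
independent fair bits. In the latter the queries are independent of $\Phi$, so a
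collision has probability at most $Q^22^{-h\beta}$. This bounds the distance
between the two experiments. It is negligible because $h\beta/\log N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Apply Theorem \ref{thm:gen} with $b=\lfloor(\log K)/6\rfloor$. For large $N$ we
have $N^{\alpha/4}\le\sigma\le N$ and $2^\beta\ge N^{\alpha/13}$. Put
$h=\lceil13a/\alpha\rceil$, and let the new generator list all values of
$F_{G,\omega}$. Its output length $2^{h\beta}\sigma$ is polynomial in $N$ and at
least $\sigma^a$. A test with oracle access can read the whole list, so security
follows from Lemma \ref{lem:ggm}. The circuit has constant depth $4h$ and fan-in
$O(\log^9N)$. Each output bit therefore depends on $(\log\sigma)^{O(1)}$ seed bits.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first embed $f_\kappa$ in the two classes, using the repetition argument of
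Pitt and Warmuth \cite{PW} for automata. We then turn an estimator into a test.

\smallskip\noindent\textbf{Step 1.}
Fix a key $\kappa$. The machine of Theorem \ref{thm:prf} has polynomially many
configurations, and so it halts in polynomial time. Form a branching program whose
nodes are pairs consisting of a configuration and a time up to this bound. Each
node queries the bit of $x$ under the input head. Halting configurations are
sinks, and all other nodes at the final time are sinks labelled $0$. The program
computes $f_\kappa$ and has at most $N^{c_0-1}$ nodes, for an integer $c_0$ that
does not depend on $\kappa$ or $N$.

Given $s$, put $N=\lfloor s^{1/c_0}\rfloor$. Applied to the first $N$ coordinates
of a word of length $s$, the function $f_\kappa$ belongs to $\mathcal B(s)$.

Next define a DFA whose states are pairs consisting of a node of the program and
a position $i\in[N]$. On reading a letter, it follows the corresponding edge if
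the current node queries coordinate $i$, and otherwise keeps the node. It then
advances $i$ cyclically. Sinks are never left, and the DFA accepts at sinks
labelled $1$. It has at most $N^{c_0}\le s$ states. Let $\iota(x)$ be the word $x$
repeated $N^{c_0-1}$ times and padded with zeros to length $s$. Until a sink is
reached, each pass over $x$ follows at least one edge. Hence the DFA outputs
$f_\kappa(x)$ on $\iota(x)$. Define $\mu_s$ as the law of $\iota(x)$ for uniform
$x\in\bits^N$.

\smallskip\noindent\textbf{Step 2.}
In either setting, oracle access to $f_\kappa$ suffices to simulate a
\emph{trial}. A trial draws and labels $n$ examples, answers the estimator's
queries if these are allowed, draws a new word, and obtains a prediction. Only
then does it query the label of the new word and record whether the prediction
was wrong.

Suppose that an estimator violates the asserted bound for infinitely many $s$.
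Define the following oracle test with parameter $N$. For every $s$ with
$\lfloor s^{1/c_0}\rfloor=N$ and every $n\le s^a$, run $Ns^{2c}$ trials with fresh
randomness. Output $1$ if, for some pair $(s,n)$, the fraction of errors is below
$1/2-s^{-c}/2$. There are polynomially many pairs, so the test is efficient.

For infinitely many $N$, one of these pairs has risk below $1/2-s^{-c}$ over the
whole class. By Step 1 this applies to every key. Given the key, the trials are
independent. Hoeffding's inequality shows that the test outputs $1$ on the oracle
$f_\kappa$ with probability at least $1-e^{-N/2}$.

Now let the oracle be a uniform function. The point of $\bits^N$ underlying each
new word is uniform and independent of all earlier queries. The probability that
any such point has already been queried is at most $N^{O(1)}2^{-N}$. Replacing its
label by a fresh coin on this event makes all error indicators independent fair
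bits. By Hoeffding's inequality and a union bound, the test outputs $1$ with
probability at most $N^{O(1)}(e^{-N/2}+2^{-N})$. Its advantage thus tends to one
along a subsequence, contradicting Theorem \ref{thm:prf}.\qed

\end{document}
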